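# Exponential growth of the vorticity gradient for smooth finite-energy Euler flows on the cylinder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a solution of the two-dimensional Euler equations on the flat cylinder $\mathbb R\times\mathbb T$ whose vorticity is $C^\infty$ and compactly supported, and whose vorticity gradient grows at least exponentially for all time. To our knowledge, this is the first smooth finite-energy solution with exponential gradient growth in a domain without boundary.

## 1. Introduction

Consider the Euler equations
$$\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp(-\Delta)^{-1}\omega,\qquad \nabla^\perp=(\partial_2,-\partial_1).$$
For smooth solutions, $\|\nabla\omega(t)\|_\infty$ grows at most double exponentially. This rate is attained in domains with boundary: the disc [KS], the half-plane [Z2] and the hemisphere [CFQ]. Without a boundary, the following weaker question has been open.

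> Can the vorticity gradient of a smooth finite-energy solution grow exponentially for all time?

The best previous results are as follows.

- On $\mathbb T^2$, Denisov [D] obtained superlinear growth for smooth data. Zlatoš [Z1] obtained exponential growth for vorticity that is only $C^{1,\alpha}$, and exponential growth of $\nabla^2\omega$ for smooth data.
- For vorticity in $C_c^\infty(\mathbb R^2)$, Choi and Jeong [CJ] obtained linear growth. Jeong, Yao and Zhou [JYZ] improved this to $\limsup\|\nabla\omega(t)\|_\infty/(t\log t)=\infty$, which they also proved for an open set of data on $\mathbb T^2$.
- Alazard and Said [AS] proved that the gradient is unbounded for generic data in $W^{1,p}(\mathbb T^2)$, $p>2$.
- Chen and Zhang [CZ] constructed finite-energy vorticity in $H^\infty(\mathbb R^2)$, not compactly supported, with growth faster than $\exp(t/\log_*t)$. They point out that their method does not reach $e^{ct}$. Their second, double exponential, example has infinite energy and unbounded velocity.

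We answer the question on the cylinder $\mathbb R\times\mathbb T$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$.

**Theorem 1.** *There are $c>0$ and $\omega_0\in C_c^\infty(\mathbb R\times\mathbb T)$, odd in $x_2$ and with velocity in every $H^n$, such that the Euler solution satisfies, for every $t\ge0$,*
$$\|\nabla\omega(t)\|_{L^\infty}\ge c\,e^{ct}.$$
*Moreover, $\|\nabla\omega(t)\|_{L^p}\ge c\,e^{c(1-1/p)t}$ for $1<p<\infty$, and $\|\omega(t)\|_{C^\alpha}\ge c\,e^{c\alpha t}$ for $0<\alpha<1$.*

We do not settle the same question on $\mathbb T^2$ or $\mathbb R^2$, nor the double exponential question of [KS]. The proof uses the exponential decay of the Biot–Savart kernel for odd vorticity on the cylinder.

**Method.** In broad outline, our argument resembles the scheme of Misiołek and Yoneda [MY], which builds on Bourgain and Li [BL]; see also Koch [K]. One takes a symmetric flow with large Lagrangian deformation, adds a perturbation too weak to destroy that deformation, and reads off growth in $W^{1,p}$. We use none of the results of [MY].

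The difficulty is to keep one fixed perturbation harmless for infinite time. We place it at the rear stagnation point of a travelling vortex pair, as in [JYZ, CZ]. Part of it travels around the pair and returns to that point, where it could destroy the hyperbolicity. Three ingredients prevent this.

1. A second, slightly faster pair runs ahead. Its strain slowly shrinks the body of fluid carried by the first pair, so the perturbation is expelled after one circuit.
2. An area estimate shows that the part not yet expelled is exponentially small. It requires no derivative bounds on the perturbation.
3. The pairs are solved backward in time and the perturbation forward. A fixed point theorem couples the two.

The first ingredient is a Melnikov-type computation; compare [RLW] and the eroding dipoles of [CGV]. Area arguments at a saddle go back to [D]. The energy method of Section 4 is Arnold's [A]. Backward constructions of vortex pairs appear in [DDMP].

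## 2. Preliminaries

By scaling, we may work on $\mathbb R\times(\mathbb R/2\pi L\mathbb Z)$ with $L\ge10$. Put
$$\nu=\frac1{100L}.$$
Parameters are fixed in the order $r,\eta,L,\delta,\varepsilon,t_0$. We work on $[t_0,T]$ with $T$ arbitrary, and no constant depends on $T$. The constants $C,c>0$ depend at most on $r$, and $C_L$ may also depend on $L$.

### The Green function

An odd vorticity is determined by its restriction to $S=\mathbb R\times(0,\pi L)$. Its stream function is $G\omega=\int_SG(\cdot,y)\omega(y)\,dy$, where
$$G(x,y)=\frac1{4\pi}\log\frac{\cosh\frac{x_1-y_1}L-\cos\frac{x_2+y_2}L}{\cosh\frac{x_1-y_1}L-\cos\frac{x_2-y_2}L}
=\sum_{n\ge1}\frac{e^{-n|x_1-y_1|/L}}{\pi n}\sin\frac{nx_2}L\sin\frac{ny_2}L.\tag{2.1}$$
With $\zeta=x_1-y_1+ix_2$, differentiation gives
$$4\pi|\nabla_xG|=\frac{2\sin(y_2/L)}{L\,|\cosh(\zeta/L)-\cos(y_2/L)|}\le\frac{4y_2}{(x_1-y_1)^2}.\tag{2.2}$$
Let $k(x)=(1+|x|^{-1})e^{-|x|/L}$. Then
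$$G(x,y)+|\nabla_xG(x,y)|\le C_Lk(x-y),\qquad \int_Ek\le C|E|^{1/2}\quad\text{if }|E|\le1.\tag{2.3}$$

A *drift* is a divergence-free field $b$ on the cylinder, with $b_1$ even and $b_2$ odd in $x_2$, that is continuous in time with values in every $C_b^n$. For smooth, odd, compactly supported data, the equation
$$\partial_tf+(b+\nabla^\perp Gf)\cdot\nabla f=0\tag{2.4}$$
has a unique spatially smooth solution, forward and backward, on any bounded time interval. The solution depends continuously on the data and on $b$. This is the classical two-dimensional theory [MB, Chapters 3–4], whose proof is unaffected by $b$.

### The model flow

In its moving frame, a planar point-vortex pair has stream function
$$\Psi_0(x)=\log\frac{x_1^2+(x_2+1)^2}{x_1^2+(x_2-1)^2}-x_2 .$$
Its velocity $v=\nabla^\perp\Psi_0$ satisfies
$$v_1-iv_2=\frac4{1+(x_1+ix_2)^2}-1.$$
The only stagnation points are the saddles $x^\pm=(\pm\sqrt3,0)$, where $Dv(x^\pm)=\mp\operatorname{diag}(\lambda,-\lambda)$ with $\lambda=\sqrt3/2$.

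In $\{x_2\ge0\}$, the zero set of $\Psi_0$ consists of the *axis* $\{x_2=0\}$ and the *arch*
$$x_1^2=2x_2\coth(x_2/2)-1-x_2^2 .$$
On the axis the flow runs from $x^-$ to $x^+$ and from $x^-$ to $-\infty$. The arch is an orbit from $x^+$ to $x^-$. It lies in
$$\Sigma=([-3,3]\times[0,3])\setminus B((0,1),\tfrac12)$$
and meets $\partial\Sigma$ only at $x^\pm$. Direct differentiation gives
$$x_1\partial_1\Psi_0\le0\ \text{ on }\Sigma,\quad\text{strictly if }x_1x_2\ne0.\tag{2.5}$$

Let $Q_\pm=\{|x_1\mp\sqrt3|\le r,\ 0\le x_2\le r\}$. Fix $r\le1/10$ so small that two conditions hold. First, $Dv$ differs from $Dv(x^\pm)$ by at most $1/100$ on $Q_\pm$, in the operator norm of the maximum norm $|\cdot|_\infty$. Second, the arch crosses the top of each box once, transversally, and avoids the vertical sides.

Finally, put $I=(-\sqrt3-\frac r2,\,-\sqrt3+\frac r2)$.

## 3. The perturbation

**Proposition 2.** *There is $\eta>0$, and for each $L\ge10$ there is $\delta\in(0,1]$, with the following property. Let $s(t)=Ae^{-\mu t}$, with $A>0$ and $0<\mu\le\nu/10$, and let $t_0$ be large in terms of $L,A,\mu$.*

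*Suppose that a drift $b$ and a function $\Psi\in C^1([t_0,T]\times\Sigma)$ vanishing on the axis satisfy, at all times,*
$$\|b-v\|_{C^1(\Sigma)}+\|\Psi-\Psi_0\|_{C^1(\Sigma)}\le\eta,\qquad b_1\le-\tfrac12\ \text{ for }x_1\le-3,\tag{H1}$$
$$\big|(\partial_t+b\cdot\nabla)\Psi-2s(t)\,x_1\partial_1\Psi_0\big|\le\eta\,s(t)\,x_2\quad\text{on }\Sigma.\tag{H2}$$
*Let $f$ solve (2.4). Assume that, in $S$, the datum $f(t_0)$ takes values in $[0,\delta]$, is supported in $\{|x_1+\sqrt3|<r,\ 0<x_2<e^{-t_0}\}$, and equals $\delta$ on $I\times\{e^{-t_0}/2\}$. Write $D_t=S\cap\operatorname{supp}f(t)$. Then, for $t\in[t_0,T]$:*

*(a) $D_t\subset\Sigma\cup\{x_1\le-3\}$, and $m(t):=\int_{D_t}e^{-|y|/L}dy\le e^{-\nu t}$.*

*(b) For every $x_1\in I$ there is $x_2\in(0,2e^{-\nu t/2}]$ with $f(t,x)=\delta$.*

**Proof.** Put $u_f=\nabla^\perp Gf$. A *particle* is a trajectory $X(t)$ of $b+u_f$ starting in $D_{t_0}$. The area of a set of particles does not depend on time.

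We take $t_0$ so large that $e^{-\nu t/8}\le s(t)\le1$. Since $|D_t|\le e^{-t_0}$, (2.3) also gives $|u_f|\le\eta$. A particle that reaches $x_1=-3$ therefore moves left afterwards with speed at least $1/3$. We say that it has *escaped*.

For small $\eta$, both $b$ and $b+u_f$ cross the top of $Q_-$ downward. Their horizontal components point away from $x^-$ in $Q_-\cap\{|x_1+\sqrt3|\ge r/2\}$. In $Q_+$ these directions are reversed. Since $b_2=\Psi=0$ on the axis,
$$\pm b_2\ge\tfrac34x_2\ \text{ in }Q_\pm,\qquad |b_2|+|\Psi|\le Cx_2\ \text{ in }\Sigma.\tag{3.1}$$

Let $p_\pm(t)$ be the trajectories of $b$ with $p_+(t_0)=x^+$ and $p_-(T)=x^-$. They stay on the axis, within $r/2$ of $x^\pm$. Define
$$M_\pm(t)=\int_{D_t}k(y-p_\pm(t))\,dy,\qquad d_-(t)=e^{-\nu t},\qquad d_+(t)=e^{-3\nu t/4}.$$
For $t\le10t_0$, both $m$ and $M_\pm$ are at most $Ce^{-t_0/2}\le e^{-\nu t}$. We assume that
$$M_\pm\le C_*d_\pm\quad\text{on }[t_0,T'],\tag{3.2}$$
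and improve $C_*$ to $C_*/2$, where $C_*\ge2$ depends only on $r$. By continuity, (3.2) then holds up to $T$. Steps 1–4 concern times up to $T'$.

**Step 1: the self-induced velocity.** Let $x\in\Sigma$. We split $\int_{D_t}k(x-y)\,dy$ at $|x-y|=\rho$ in two ways.

First take $\rho=e^{-\nu t/2}$. Since $m\le CM_-$, the integral is at most $C(\rho+m/\rho)\le CC_*e^{-\nu t/2}$.

Next take $\rho=|x-p_\pm|$. Outside the disc we have $|y-p_\pm|\le2|x-y|$, and so $k(x-y)\le Ck(y-p_\pm)$. The integral is thus at most $C(|x-p_\pm|+M_\pm)$.

For $\delta$ small in terms of $L$ and $C_*$, (2.3) now gives
$$|u_f(t,x)|\le e^{-\nu t/2},\qquad |u_f(t,x)|\le\tfrac1{20}\big(|x-p_\pm|_\infty+d_\pm\big).\tag{3.3}$$

**Step 2: the route of a particle.** While a particle is in $\Sigma$, (H2) and (3.3) give
$$\frac d{dt}\Psi(t,X)=2sX_1\partial_1\Psi_0(X)+O\big(\eta sX_2+e^{-\nu t/2}\big).\tag{3.4}$$
The initial value of $\Psi$ and the integral of the right side tend to zero as $t_0\to\infty$. Hence $|\Psi_0(X)|\le2\eta$. Since also $v_1\le-5/9$ on $x_1=3$, the particle can leave $\Sigma$ only by escaping. This proves the inclusion in (a).

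By Gronwall's inequality, a particle within $O(\eta)$ of the axis or the arch follows the corresponding orbit of $v$, up to $O(\eta)$, for bounded times. We use this between the boxes.

*(i) First stay in $Q_-$.* Here $\dot X_2\le-\frac34X_2+e^{-\nu t/2}$, so
$$X_2\le2e^{-\nu t/2}.\tag{3.5}$$
Suppose the particle leaves $Q_-$ at time $t_1$. If it leaves to the left, it escapes by time $t_1+C$. Otherwise it enters $Q_+$ at a time $t_2\le t_1+C$. In that case (3.1) and (3.3) give $X_2(t_2)\le Ce^{-\nu t_2/2}$.

*(ii) Stay in $Q_+$.* Suppose it leaves $Q_+$, necessarily through the top, at time $t_3$. Let $\tau\in(t_2,t_3)$ be the first time at which $X_2=e^{-\nu t/3}$. On $[\tau,t_3]$ we have $\dot X_2\ge X_2/2$. Therefore $t_3\le2\tau$ and $X_2(t)\le re^{-(t_3-t)/2}$ on this interval. By (2.5), (3.1) and (3.4),
$$\Psi(t_3,X(t_3))\le C_Le^{-\nu\tau/3}+C\eta s(t_3)\le C\eta s(t_3).$$
The last inequality uses $e^{-\nu\tau/3}\le e^{-\nu t_3/6}$ and $s(t_3)\ge e^{-\nu t_3/8}$.

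*(iii) The arch.* Since $|\Psi_0(X)|\le2\eta$, the exit point is within $O(\eta)$ of the arch. The particle follows the arch and enters $Q_-$ through the top at a time $t_4\le t_3+C$. By the strict inequality in (2.5), $\Psi$ decreases along the way by at least $(c-C\eta)s(t_3)$.

*(iv) Second stay in $Q_-$.* Now
$$X_2(t)\le re^{-3(t-t_4)/4}+2e^{-\nu t/2},\tag{3.6}$$
so $\Psi$ increases by at most $C\eta s(t_3)$. Fix $\eta$ so small that the decrease in (iii) dominates. Throughout this stay we then have
$$\Psi(t,X)\le-cs(t_3),\qquad\text{and hence, by (3.1),}\qquad X_2\ge cs(t_3).$$
Comparison with (3.6) shows that the stay lasts at most $\nu t_3/6+C$.

On the right side of $Q_-$ we have $\partial_2\Psi>0$, and so $\Psi\ge0$. The particle must therefore leave through the left side. There $|\Psi_0|\le2\eta$ forces $X_2\le C\eta$, so it escapes within a further bounded time.

In summary, a particle visits $Q_+$ at most once, and if it leaves $Q_+$ at time $t_3$, it escapes by time $(1+\nu)t_3$. Moreover,
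$$|X(t)-p_-(t)|\ge cs(t)\quad\text{for all }t\ge t_1.\tag{3.7}$$

**Step 3: few particles linger at a saddle.** Fix a sign and drop it from $Q,p,d,M$. For a particle in $Q$, let $Y=X-p$, with unstable and stable coordinates $Y_u,Y_s$. By (H1) and (3.3),
$$|\dot Y_u-\lambda Y_u|,\ \ |\dot Y_s+\lambda Y_s|\ \le\ \tfrac14\max(|Y|_\infty,d).$$
If the particle stays in $Q$ during $[t_a,t_b]$, then on that interval
$$|Y(t)|_\infty\le\max\big\{d(t),\ e^{-(t-t_a)/2},\ e^{-(t_b-t)/2}\big\}.\tag{3.8}$$
Indeed, suppose $|Y(t)|_\infty>d(t)$. If $|Y_u|\ge|Y_s|$, both inequalities persist forward in time, and $|Y_u|$ grows at rate at least $\lambda-\frac14>\frac12$. If $|Y_s|\ge|Y_u|$, the same holds for $|Y_s|$ backward in time, because $\nu<\frac12$. Since $|Y|_\infty\le1$ in $Q$, (3.8) follows.

For $t\ge2t_0$, call a particle *old* if it stayed in $Q$ during $[(1-4\nu)t,t]$. Let $d(t)\le\rho\le1$, and consider the old particles with $|Y(t)|_\infty\le\rho$. For these, the argument above allows us to replace the last term in (3.8), evaluated at $t'\le t$, by $\rho e^{-(t-t')/2}$. Take
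$$t'=t-2\log(\rho/d(t))\ge(1-2\nu)t.$$
Then $|Y(t')|_\infty\le\max\{d(t'),e^{-\nu t},d(t)\}=d(t')$. The area of these particles is therefore at most
$$4d(t')^2\le4d(t)^2\big(\rho/d(t)\big)^{4\nu}.$$
Summing over dyadic $\rho$, and separately taking $\rho=1$, we conclude:
$$\text{old particles contribute at most }Cd(t)\text{ to }M(t),\text{ and have area at most }4d(t)^{2-4\nu}.\tag{3.9}$$

**Step 4: closing the bootstrap.** Recall that $\nu\le10^{-3}$. Particles still in stage (i) at a time $t\ge2t_0$ are old for $Q_-$. Their area is at most $4e^{-1.99\nu t}$.

A particle that is in $Q_+$ at a time $t\ge3t_0$, but is not old, was in stage (i) at time $(1-5\nu)t$. Such particles have area at most $4e^{-1.9\nu t}$. With (3.9), this gives $|D_t\cap Q_+|\le8e^{-1.49\nu t}$.

By Step 2, a particle that has not escaped at a time $t\ge4t_0$ was in stage (i) at time $(1-3\nu)t$, or in $Q_+$ at time $(1-2\nu)t$. These particles have area at most $12e^{-1.48\nu t}$.

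A particle that escaped before time $0.9t$ has $|X(t)|\ge t/30$. So for $t\ge10t_0$,
$$m(t)\le12e^{-1.33\nu t}+e^{-t/(30L)}\le13e^{-1.3\nu t}\le e^{-\nu t}.$$
Using (3.7), (3.9) and (2.3), we obtain
$$M_-\le Cd_-+Cm/s\le Cd_-,\qquad M_+\le Cd_++Ce^{-0.95\nu t}+Cm\le Cd_+.$$
The final constant $C$ does not depend on $C_*$. Choosing $C_*\ge2C$ closes the bootstrap and proves (a).

**Step 5: proof of (b).** Start particles on $\bar I\times\{e^{-t_0}/2\}$, and stop each one when $X_1$ reaches $\partial I$. The crossing is transversal, so the stopped value of $X_1$ at time $t$ depends continuously on the starting point. This map fixes both endpoints of $\bar I$, and hence takes every value in $I$. A value in $I$ comes from an unstopped particle. That particle carries $f=\delta$ and satisfies (3.5). ∎

## 4. A stable vortex profile

Let $B$ be the closed disc of radius $3$ about $0$, and let $\langle\cdot,\cdot\rangle$ be the inner product of $L^2(B)$. Let $N$ denote convolution with $-\frac1{2\pi}\log|\cdot|$. We identify a kernel $K$ on $B\times B$ with its integral operator.

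**Lemma 3.** *There are $c_0>0$, a smooth bounded nondecreasing function $\gamma\ge0$, and a smooth radial function $\psi_*$ with negative radial derivative away from $0$, such that the following holds. Let $K$ be a smooth symmetric kernel with $\|K\|_{C^1}$ sufficiently small.*

*(a) There are a smooth function $W$ and an affine function $a$ such that, on $B$,*
$$W=\gamma(\Lambda),\qquad\Lambda=(N+K)W+a,\qquad\int W=4\pi,\qquad\int yW=0.$$
*The function $W$ is constant on $|y|\le3/4$ and zero on $|y|\ge3/2$. As $\|K\|_{C^1}\to0$, we have $\Lambda\to\psi_*$ in $C^1(B)$.*

*(b) Let $\mathcal E(w)=\frac12\langle w,(N+K)w\rangle$. Suppose $w$ is supported in $B$ and equimeasurable with $W$, with $\int yw=0$ and $\|w-W\|_2\le c_0$. Then*
$$\mathcal E(W)-\mathcal E(w)\ge c_0\|w-W\|_2^2.$$

**Proof.** Let $W_*$ be smooth, radial and nonincreasing, of mass $4\pi$, constant on $|y|\le1$ and zero on $|y|\ge1+\theta$. Put $\psi_*=NW_*$. Then $W_*=\gamma(\psi_*)$ for a smooth nondecreasing $\gamma$ that vanishes near $-\infty$ and is constant near $+\infty$.

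We claim that, for small $\theta$, every $\phi$ with $\nabla\phi\in L^2(\mathbb R^2)$ satisfies
$$\int\gamma'(\psi_*)(\phi-a_\phi)^2\le\tfrac34\|\nabla\phi\|_2^2.\tag{4.1}$$
Here $a_\phi$ is the affine function with the same Fourier modes $|n|\le1$ as $\phi$ on the unit circle.

To see this, apply the Dirichlet principle inside and outside that circle. It gives $\|\nabla\phi\|_2^2\ge4\pi\sum|n||\phi_n|^2$, where $\phi_n$ are the Fourier coefficients. So $|\nabla a_\phi|\le C\|\nabla\phi\|_2$, and the angular $L^2$ norm of $\phi-a_\phi$ on the unit circle is at most $\frac12\|\nabla\phi\|_2$. By radial integration, this norm is at most $(\frac12+C\sqrt\theta)\|\nabla\phi\|_2$ on circles of radius $\varrho\in[1,1+\theta]$.

As $\theta\to0$, we have $\max W_*\to4$, and $\psi_*'\to-2$ on $[1,1+\theta]$. Hence
$$\int\gamma'(\psi_*)\,\varrho\,d\varrho=\int\frac{W_*'}{\psi_*'}\,\varrho\,d\varrho\longrightarrow2.$$
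This proves (4.1). Fix such a $\theta<1/4$.

(a) We apply the implicit function theorem at $(W,a,K)=(W_*,0,0)$ to
$$(W,a)\longmapsto\Big(W-\gamma\big((N+K)W+a\big),\ \int W-4\pi,\ \int yW\Big),\qquad W\in C(B).$$
The derivative is Fredholm of index zero. An element $(g,a)$ of its kernel satisfies $g=\gamma'(\psi_*)(\phi+a)$, where $\phi=Ng$, and $g$ is orthogonal to affine functions. Thus $a$ minimizes $\int\gamma'(\psi_*)(\phi+a)^2$ among affine functions. By (4.1),
$$\|\nabla\phi\|_2^2=\langle g,\phi+a\rangle=\int\gamma'(\psi_*)(\phi+a)^2\le\tfrac34\|\nabla\phi\|_2^2.$$
So $g=0$ and $a=0$, and the derivative is invertible. The convergence of $\Lambda$ and the support properties follow. Smoothness follows from elliptic regularity.

(b) Put $g=w-W$, which is orthogonal to affine functions. Put also $\phi=Ng$ and $\mathcal D=-\langle g,\Lambda\rangle$. Then
$$\mathcal E(W)-\mathcal E(w)=\mathcal D-\tfrac12\|\nabla\phi\|_2^2-\tfrac12\langle g,Kg\rangle.$$
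Let $\Gamma$ be the primitive of $\gamma$ that vanishes near $-\infty$. Its Legendre transform $J$ is bounded on the range of $\gamma$. For any bounded $\chi$,
$$J(w)\ge w(\Lambda+\chi)-\Gamma(\Lambda+\chi),\qquad J(W)=W\Lambda-\Gamma(\Lambda).$$
Since $\int_BJ(w)=\int_BJ(W)$, we obtain
$$\mathcal D\ge\langle g,\chi\rangle-\int_B\big[\Gamma(\Lambda+\chi)-\Gamma(\Lambda)-\gamma(\Lambda)\chi\big].$$
The choice $\chi=g/\|\gamma'\|_\infty$ gives $\mathcal D\ge c\|g\|_2^2$.

Now take $\chi=\frac43(\phi-a_\phi)$, which satisfies $\|\chi\|_{L^\infty(B)}\le C\|g\|_2$. Taylor's formula and (4.1) give
$$\mathcal D\ge\tfrac23\|\nabla\phi\|_2^2-C\big(\|\Lambda-\psi_*\|_\infty+\|g\|_2\big)\|g\|_2^2.$$
Hence $\mathcal E(W)-\mathcal E(w)\ge\frac14\mathcal D-o(1)\|g\|_2^2$ as $\|K\|_{C^1}+\|g\|_2\to0$. This proves (b). ∎

## 5. Two vortex pairs

Write $G=-\frac1{2\pi}\log|x-y|+R(x,y)$. The function $R$ is smooth in $S\times S$, symmetric, and invariant under horizontal translations.

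For $z=(0,h)$ with $\frac12\le h\le\frac32$, let $K_h(y,y')$ be $R(z+\varepsilon y,z+\varepsilon y')$ minus its first-order Taylor polynomial in $(y,y')$ at $0$. Both $K_h$ and $\partial_hK_h$ are $O(\varepsilon^2)$ in every $C^n(B\times B)$.

Let $H_1=1$ and $H_2=2000/2001$. Let $W_j,\Lambda_j$ be given by Lemma 3 with $K=K_{H_j}$. Define
$$V_j(h)=\frac1{4\pi}\iint\partial_{x_2}R(z+\varepsilon y,z+\varepsilon y')\,W_j(y)W_j(y')\,dy\,dy',\qquad U_j=V_j(H_j).$$
By (2.1), $V_j(h)\to L^{-1}\cot(h/L)$ smoothly as $\varepsilon\to0$. For $L$ large and $\varepsilon$ small, $U_2-U_1$ is therefore close to $1/2000$. Thus
$$\mu:=\frac{U_2-U_1}L\in\Big[\frac\nu{40},\frac\nu{10}\Big].$$
Put
$$Z^j(t)=(U_jt,H_j),\qquad\sigma(t)=e^{-\mu t},\qquad s(t)=4L^{-2}\sin(H_2/L)\,\sigma(t).$$

Let $\mathcal K$ be the set of pairs $\varphi=(\varphi_1,\varphi_2)$ of continuous functions on $[t_0,T]\times\bar B(0,\frac14)$ that are harmonic in space and satisfy $|\varphi_j|\le\sigma^2$. Fix a smooth cutoff $\chi_0$, compactly supported in $B(0,\frac14)$ and equal to $1$ on $B(0,\frac18)$. Set $\hat\varphi=\sum_j(\chi_0\varphi_j)(t,x-Z^j)$ in $S$, extended oddly.

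For $\varphi\in\mathcal K$, solve backward in time
$$\partial_t\Omega+\nabla^\perp(G\Omega+\hat\varphi)\cdot\nabla\Omega=0,\qquad\Omega(T)=\sum_{j=1}^2\varepsilon^{-2}W_j\Big(\frac{x-Z^j(T)}\varepsilon\Big)\ \text{ in }S.\tag{5.1}$$
Write $\Omega=\omega_1+\omega_2$ for the two transported pieces, and $z^j=(\xi_j,h_j)$ for their centres of mass in $S$.

**Proposition 4.** *Take $L$ large, then $\varepsilon$ small, then $t_0$ large. Uniformly in $T$, $\varphi\in\mathcal K$ and $t\in[t_0,T]$:*

*(a) $|z^j-Z^j|\le C_L\sigma$ and $S\cap\operatorname{supp}\omega_j\subset B(z^j,3\varepsilon)$, and each norm $\|\omega_j\|_{H^n}$ is bounded.*

*(b) The drift $b(t,x)=\nabla^\perp G\Omega(t,x+\xi_1e_1)-\dot\xi_1e_1$ satisfies (H1) and (H2) for a suitable $\Psi$.*

**Proof.** Fix $j$, and omit it where no confusion arises. Write
$$\omega_j(t,z+\varepsilon y)=\varepsilon^{-2}w(t,y),\qquad g=w-W.$$
Then $w$ is equimeasurable with $W$, and $g$ is orthogonal to affine functions.

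Let $\Theta_t$ be the flow of $\varepsilon^{-2}\nabla^\perp\Lambda$, with $\Lambda$ cut off near $\partial B$. It preserves $W$. By Lemma 3(a), there is a compact annulus $\mathcal A$, foliated by regular closed level curves of $\Lambda$, such that
$$\{0.6\le|y|\le2.1\}\subset\mathcal A\subset\{0.5<|y|<2.5\}.$$
The orbits in $\mathcal A$ are periodic, with smoothly varying period. Each spatial derivative of $\Theta_{\pm t}$ on $\mathcal A$ therefore grows at most polynomially in $t$.

Put $\tilde g=g\circ\Theta_t$. We argue by continuity backward from $T$, assuming for both vortices that
$$|z-Z|\le\tfrac1{20},\quad\|g\|_2\le c_0,\quad\|\tilde g\|_{H^3}\le1,\quad\operatorname{supp}\tilde g\subset\{\tfrac23\le|y|\le2\}.\tag{5.2}$$
In particular, $w$ is supported in the interior of $B$.

**Step 1: the centres.** The external stream function is $P_j=G\omega_{3-j}+\hat\varphi$. By (2.1) and interior estimates for harmonic functions, its $C^n$ norm on $B(Z^j,\frac18)$ is at most $C_{L,n}\sigma$.

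The logarithmic part of the self-interaction does not move the centre of mass. The regular part does not move it vertically, by the symmetry and translation invariance of $R$. Since $\int g=0$, we get
$$\dot h=-\partial_1P_j(z)+O_L(\varepsilon\sigma),\qquad\dot\xi=V_j(h)+\partial_2P_j(z)+O_L\big(\varepsilon\sigma+\varepsilon\|g\|_2\big).\tag{5.3}$$
Integrating the first equation from $T$ gives $|h-H_j|\le C_L\sigma$.

**Step 2: the energy estimate.** With $K=K_{H_j}$, the equation for $w$ reads
$$\varepsilon^2\partial_tw+\nabla^\perp(\Xi+q)\cdot\nabla w=0,\qquad\Xi=\Lambda+(N+K)g+\ell(t)\cdot y.$$
Here $\ell(t)\in\mathbb R^2$ collects the terms linear in $y$, and
$$q=(K_h-K)w+P_j(z+\varepsilon y)-P_j(z)-\varepsilon y\cdot\nabla P_j(z).$$
By Step 1, $\|q\|_{C^n(B)}\le C_{L,n}\varepsilon^2\sigma$.

Since $\int yw=0$ at all times, we have $\int w\nabla^\perp(\Xi+q)=0$. Also, $W\nabla\Lambda=\nabla\Gamma(\Lambda)$ is the gradient of a compactly supported function. It follows that $|\ell|\le C_L(\|g\|_2+\sigma)$.

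The function $\Xi$ differs from $(N+K)w$ by an affine function. Therefore
$$\frac d{dt}\mathcal E(w)=\langle\Xi,\partial_tw\rangle=\varepsilon^{-2}\int\nabla^\perp q\cdot\big(w\nabla\Xi-W\nabla\Lambda\big)=O_L\big(\sigma(\|g\|_2+\sigma)\big).$$
Integrate from $T$ and apply Lemma 3(b). The quantity $e(t)=\sup_{[t,T]}\|g\|_2$ satisfies $e^2\le C_L\sigma(e+\sigma)$. Together with (5.3), this gives
$$\|g\|_2+|\ell|+|z-Z|\le C_L\sigma,\tag{5.4}$$
with $C_L$ independent of $\varepsilon$. This improves the first two bounds in (5.2).

**Step 3: smoothness and support.** In this step, constants may depend on $L,\varepsilon,n$. Put $\beta=\varepsilon^{-2}\nabla^\perp(\Xi-\Lambda+q)$, and let $\tilde\beta$ be its pullback by $\Theta_t$. On $\mathcal A$, the field $\tilde\beta$ is divergence-free and
$$\partial_t\tilde g+\tilde\beta\cdot\nabla(W+\tilde g)=0.$$
For $n\ge3$, elliptic regularity, interpolation and (5.4) give
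$$\|\beta\|_{H^n(B)}\lesssim\|g\|_{H^{n-1}}+\sigma\lesssim\sigma^{1/n}\big(1+\|g\|_{H^n}\big).$$
Composition with $\Theta_{\pm t}$ costs only powers of $t$, which are absorbed by a power of $\sigma$. So
$$\|\tilde\beta\|_{H^n(\mathcal A)}\lesssim\sigma^{1/(2n)}\big(1+\|\tilde g\|_{H^n}\big).$$
The usual commutator estimate and (5.2) now yield
$$\Big|\frac d{dt}\|\tilde g\|_{H^n}\Big|\lesssim\|\tilde\beta\|_{H^3}\|\tilde g\|_{H^n}+\|\tilde\beta\|_{H^n}\big(1+\|\tilde g\|_{H^3}\big)\lesssim\sigma^{1/(2n)}\big(1+\|\tilde g\|_{H^n}\big).$$
Since $\tilde g(T)=0$, Gronwall's inequality gives $\|\tilde g\|_{H^n}\lesssim\sigma^{1/(2n)}$ for every $n\ge3$. Hence every $\|g\|_{H^n}$ is bounded. The case $n=3$, with $t_0$ large, improves the third bound in (5.2).

For large $t_0$ we also have $\int_t^T\|\tilde\beta\|_{L^\infty(\mathcal A)}\le1/100$. The function $W+\tilde g$ is transported by $\tilde\beta$ and equals $W$ at time $T$. Thus $\tilde g$ is supported in $\{0.74\le|y|\le1.51\}$. This closes the bootstrap and proves (a).

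**Step 4: the hypotheses (H1) and (H2).** Here $o(1)$ denotes a quantity that can be made uniformly small by taking $L$ large, then $\varepsilon$ small, then $t_0$ large. Define
$$\Psi^h(x)=\int G\big(x,(0,h)+\varepsilon y\big)W_1(y)\,dy-V_1(h)x_2,\qquad\Psi(t,x)=\Psi^{h_1(t)}(x).$$
This function vanishes on the axis. By (2.1),
$$\Psi^h(x)=\Psi_0(x/h)+o(1)\tag{5.5}$$
in $C^3$ with respect to $(h,x)$, for $h$ near $1$ and $x\in\Sigma$.

The first term of the series in (2.1), together with (5.4), gives in $C^2(\{|x|\le5\})$
$$G\omega_2(t,x+\xi_1e_1)=s\,\big[L^2e^{x_1/L}\sin(x_2/L)+o(1)\big]=s\,\big[Lx_2+x_1x_2+o(1)\big].$$
Since $\nabla\hat\varphi=O(\sigma^2)$, equations (5.3) become
$$\dot h_1=-s\,(1+o(1)),\qquad\dot\xi_1-V_1(h_1)=s\,(L+o(1)).$$
Because $\int g_1=0$, the stream function generated by $g_1$ is $O_L(\varepsilon\sigma)$ in $C^2(\Sigma)$. Consequently,
$$b=\nabla^\perp\Psi+s\,\big[(x_1,-x_2)+o(1)\big]\quad\text{in }C^1(\Sigma).$$
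With (5.5), this proves the first part of (H1). For $x_1\le-3$, (2.2) gives $b_1\le-1+\frac49+o(1)$, which proves the second part.

Finally, (5.5) gives $\partial_t\Psi=\dot h_1\,\partial_h\Psi^h=s\,[x\cdot\nabla\Psi_0+o(1)]$. Therefore
$$(\partial_t+b\cdot\nabla)\Psi=s\,\big[2x_1\partial_1\Psi_0+o(1)\big]\quad\text{in }C^1(\Sigma).$$
The left side and $\partial_1\Psi_0$ both vanish on the axis. The error in brackets is therefore $o(1)x_2$, which proves (H2). ∎

## 6. Proof of Theorem 1

Fix the parameters so that Propositions 2 and 4 both apply. Choose a smooth $F_0$, with $0\le F_0\le\delta$ in $S$, supported in
$$\{|x_1-U_1t_0+\sqrt3|\le0.9r,\ \ 0<x_2<e^{-t_0}\},$$
and equal to $\delta$ where $|x_1-U_1t_0+\sqrt3|\le0.6r$ and $x_2=e^{-t_0}/2$. Extend it oddly. It does not depend on $T$.

**The fixed point.** Given $\varphi\in\mathcal K$, let $\Omega$ solve (5.1). Then solve forward in time
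$$\partial_tF+\nabla^\perp(G\Omega+GF)\cdot\nabla F=0,\qquad F(t_0)=F_0.$$
By Proposition 4, the function $f(t,x)=F(t,x+\xi_1e_1)$ satisfies the hypotheses of Proposition 2. Define
$$\varphi_j^\sharp(t,x)=GF\big(t,Z^j(t)+x\big),\qquad|x|\le\tfrac14.$$

By Proposition 2(a), the support of $F$ stays at distance at least $1/8$ from both discs $\bar B(Z^j,\frac14)$, so $\varphi_j^\sharp$ is harmonic. In the moving frame, any point $x$ of either disc and any $y\in D_t$ satisfy $|x-y|\ge|y|-C_L$. Thus (2.3) gives, for large $t_0$,
$$|\varphi_j^\sharp|\le C_Lm(t)\le C_Le^{-\nu t}\le\sigma^2.$$
So $\varphi\mapsto\varphi^\sharp$ maps the closed convex set $\mathcal K$ into itself.

This map is continuous in the uniform norm, by interior estimates for harmonic functions and continuous dependence in (2.4). Its image is uniformly Lipschitz in $(t,x)$. For the time derivative, this follows from
$$\partial_tGF(x)=\int\nabla_yG(x,y)\cdot\nabla^\perp G(\Omega+F)(y)\,F(y)\,dy$$
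and the bound on the velocity given by (2.3). The image is therefore precompact, and Schauder's theorem gives a fixed point.

At a fixed point, $\hat\varphi=GF$ near the support of $\Omega$. Hence $\omega^T=\Omega+F$ solves the unforced Euler equations on $[t_0,T]$.

**The lower bound.** The function $\omega^T(t)$ vanishes on the axis. By Proposition 2(b), over every point of an interval of length $r$, it takes the value $\delta$ at a height at most $2e^{-\nu t/2}$. Applying Hölder's inequality on vertical segments, we obtain
$$\|\nabla\omega^T(t)\|_{L^p}\ge r^{1/p}\delta\big(\tfrac12e^{\nu t/2}\big)^{1-1/p}\quad(1<p\le\infty),\qquad\|\omega^T(t)\|_{C^\alpha}\ge\delta\big(\tfrac12e^{\nu t/2}\big)^\alpha.\tag{6.1}$$

**The limit $T\to\infty$.** By Proposition 4(a), the functions $\omega^T(t_0)$ are bounded in every $H^n$ and supported in a fixed compact set. Along a sequence $T\to\infty$, they converge in $C^\infty$ to an odd, compactly supported function. Let $\omega$ be the global Euler solution with this datum at time $t_0$. By continuous dependence, $\omega$ satisfies (6.1) for every $t\ge t_0$.

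By (2.1), its velocity and all spatial derivatives decay exponentially in $x_1$, so the velocity lies in every $H^n$. The function $\omega(t_0+t,Lx)$ solves the Euler equations on $\mathbb R\times\mathbb T$ and has all the properties claimed. ∎
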